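\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{definitionalph}[theoremalph]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Av}{\operatorname{Av}_M}
\newcommand{\cemb}{\hookrightarrow_c}

\title{Endpoint Sobolev spaces determine their order and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46E35, 46B03, 46E15, 46B70}
\keywords{Sobolev spaces; isomorphic classification; complemented subspaces; elliptic operators; $K$-functionals; wave cone}

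\begin{document}

\begin{abstract}
The Sobolev spaces $W^{k,1}$ and the spaces $C^k$ on the $n$-torus are classified up to isomorphism. In both scales, the Banach space is shown to determine the dimension $n$ and, if $n\geq 2$, the order $k$. This is deduced from a general principle for integrable fields subject to a differential constraint: a complemented embedding between two spaces of such fields, the first of which is irreducible, induces a linear embedding between their wave cones. In particular, the space of integrable fields with integrable symmetric gradient in two or more variables is not isomorphic to a complemented subspace of any $W^{k,1}$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide which of the \emph{non-reflexive} spaces $W^{k,1}(\T^n)$ and $C^k(\T^n)$ are \emph{isomorphic as Banach spaces}. It turns out that, apart from functions of one variable, there are no coincidences within either scale.

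In the reflexive range the situation is the opposite. If $1<p<\infty$, then Bessel potentials show that
\begin{equation}\label{refl}
W^{k,p}(\T^n)\simeq L^p(0,1)
\end{equation}
for all $k,n\in\N$, where $\simeq$ stands for linear isomorphism. When $n=1$, this remains true for $p=1$, and $C^k(\T)\simeq C[0,1]$. Banach \cite{Banach} asked whether $C^1$ on the square is also isomorphic to $C[0,1]$. A negative answer is due to Grothendieck \cite{Gro} and Henkin \cite{Henkin}. Kislyakov \cite{Kis} found another approach, based on the Sobolev inequality, which also applies to $W^{k,1}$. These results separate one variable from several. They leave open whether
\begin{equation}\label{problem}
W^{k,1}(\T^n)\simeq W^{l,1}(\T^m)\qquad\text{or}\qquad C^k(\T^n)\simeq C^l(\T^m)
\end{equation}
can hold for distinct pairs $(k,n)$ and $(l,m)$ with $n,m\geq2$. We refer to the survey by Pe\l czy\'nski and Wojciechowski \cite{PW} for this classification problem and its history.

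The closest contribution that we know of is the recent work of Pham \cite{Pham}. He proves that $W^{k,1}(\T^n)$ contains a complemented copy of $\ell_2$ exactly when $n\geq4$, and he separates $n=2$ from $n=3$ by factoring inclusions between sequence spaces. His criteria thus sort the spaces $W^{k,1}(\T^n)$ into the classes $n=2$, $n=3$ and $n\geq4$, irrespective of $k$. The isometric problem for $W^{k,1}(\R^n)$ is solved in \cite{Hamad}. As far as we know, no two of the spaces $W^{k,1}(\T^n)$ with $n\geq4$ have been distinguished isomorphically, nor have two of them with the same $n$.

We settle both questions in \eqref{problem}. If $k,l,n,m\in\N$, then
\begin{verse}
\emph{each of the isomorphisms in \eqref{problem} exists if and only if either $(k,n)=(l,m)$ or $n=m=1$.}
\end{verse}
This is the content of Theorem \ref{class}. Its proof applies to arbitrary homogeneous elliptic operators $\mathcal A(D)$. What the associated Banach space remembers, under a natural irreducibility assumption, is the position of the ranges of the symbol $\mathcal A(\xi)$ inside their linear span. Precise statements are given in Theorems \ref{mainL1} and \ref{mainC}.

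The symmetric gradient offers an illustration. Breit, Cianchi and Spector \cite{BCS} proved that an elliptic canceling operator of order less than $n$ supports the same rearrangement-invariant Sobolev inequalities as the full gradient of that order. Such inequalities therefore cannot tell the symmetric gradient from the gradient. By contrast, the space of integrable fields with integrable symmetric gradient is not even isomorphic to a complemented subspace of any $W^{l,1}(\T^m)$; see Example \ref{exsym}.

Our argument for $W^{k,1}$ has three parts. First, any bounded operator is shown to act on rapidly oscillating plane waves as integration against a family of measures. The atoms of these measures depend linearly on the amplitude of the wave (Theorem \ref{repr}). Second, if the operator has a left inverse, then one of the resulting linear maps is injective. This compares the numbers of derivatives of top order. That is not enough, since these numbers agree for $W^{3,1}(\T^5)$ and $W^{4,1}(\T^4)$, for instance.

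The third part shows that the linear map sends wave cone into wave cone. The difficulty is that an atom can only be isolated up to an error which is small in $L^1$, where singular integrals are unbounded. Here we use the idea on which \cite{BCS} is built, and which goes back to Bourgain \cite{Bou92}: a differential constraint does not change the $K$-functional of the couple $(L^1,L^p)$. It allows us to discard the error without leaving the constraint, and then to apply Plancherel's theorem. This is done in Section \ref{S:K}.

Several other ingredients are borrowed. The study of operators on $L^1$ through the atoms of their kernels is due to Kalton \cite{Kalton}; see also \cite{ES}. Compactness of commutators with multiplications was exploited for spaces of smooth functions in \cite{Bou84}. The linearity of the atoms rests on Ornstein's non-inequality \cite{Orn}, in the form given by Kirchheim and Kristensen \cite{KK}, and is akin to the theorem of Bonami and Poornima \cite{BP} on homogeneous multipliers of $W^{k,1}$. The role of the wave cone in excluding oscillations comes from compensated compactness \cite{Tartar}. For $C^k$ we also use the structure theorem of De Philippis and Rindler \cite{DR}.

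\section{Background}

Scalars are complex. Since operators between real spaces can be complexified, our non-isomorphism results hold for real scalars as well. Given Banach spaces $X$ and $Y$, we write $X\cemb Y$ if there exist bounded operators $S:X\to Y$ and $R:Y\to X$ with $RS=I$. The letters $E$ and $F$ denote finite-dimensional Hilbert spaces, and $\Lin(E,F)$ is the space of linear maps between them.

The torus $\T^n=(\R/2\pi\Z)^n$ carries the normalized Lebesgue measure, and $\|\cdot\|_p$ is the norm in $L^p$. We set $e_\omega(x)=e^{i\omega\cdot x}$ for $\omega\in\Z^n$. The set of vectors in $\Z^n\setminus\{0\}$ with coprime coordinates is denoted by $\Xi$.

The symbol $\Av$ stands for the average over $\omega\in\{0,\dots,M-1\}^n$. The function $W_M=\Av e_\omega$ satisfies $|W_M|\leq1$, $W_M(0)=1$, and $W_M(x)\to0$ as $M\to\infty$ if $x\neq0$. Let $\mu$ be a vector measure on $\T^n$ with $|\mu|\leq\rho$, where $\rho$ is a finite measure, and let $x_0\in\T^n$. Wiener's inequalities read
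\begin{equation}\label{W1}
\Big|\Av e_{-\omega}(x_0)\int e_\omega\,d\mu-\mu(\{x_0\})\Big|\leq\int_{x\neq x_0}|W_M(x-x_0)|\,d\rho(x),
\end{equation}
\begin{equation}\label{W2}
\Av\Big|\int e_\omega\,d\mu\Big|\leq\sum_x|\mu(\{x\})|+\Big(\iint_{x\neq x'}|W_M(x-x')|\,d\rho(x)\,d\rho(x')\Big)^{1/2}.
\end{equation}
The second one follows from the Cauchy--Schwarz inequality by expanding the square. Both remainders are at most $\rho(\T^n)$ and tend to $0$ as $M\to\infty$.

A \emph{kernel} is a weak$^*$ Borel family $\kappa=(\kappa_y)_{y\in\T^m}$ of measures on $\T^n$, with values in a finite-dimensional space, such that $\int|\kappa_y|(\T^n)\,dy<\infty$. We write $\kappa[g](y)=\int g\,d\kappa_y$. The absolutely continuous and singular parts of the measures $\kappa_y$ form kernels, and the function $(x,y)\mapsto\kappa_y(\{x\})$ is Borel. For each $y$, it is nonzero at only countably many $x$. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}, any Borel set in $\T^n\times\T^m$ with countable sections over all $y$ is a countable union of Borel graphs $\{(\sigma(y),y):y\in Y\}$. We call $\sigma:Y\to\T^n$ \emph{nonsingular} if preimages of null sets are null.

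The following representation is proved in \cite{Kalton} for real scalar functions, and extends componentwise.

\begin{theoremalph}\label{kalton}
Let $U:L^1(\T^n)\to L^1(\T^m,F)$ be bounded. There exists a kernel $\kappa$, unique up to a null set of $y$, such that $Ug=\kappa[g]$ for all continuous $g$. Moreover,
\[
\int|\kappa_y|(A)\,dy\leq c\|U\|\,|A|
\]
for every Borel set $A$, where $c$ depends only on $F$.
\end{theoremalph}

Conversely, a kernel with $\int|\kappa_y|(A)\,dy\leq c'|A|$ for all $A$ defines an operator of norm at most $c'$.

The next result is \cite[Theorem 1.1]{DR}. It is local, and hence holds on the torus.

\begin{theoremalph}\label{DRthm}
Let $\mathcal L(D)$ be a homogeneous differential operator with constant coefficients, and let $\theta$ be a vector measure with $\mathcal L(D)\theta=0$. Then $d\theta/d|\theta|\in\bigcup_{\zeta\neq0}\ker\mathcal L(\zeta)$ almost everywhere with respect to the singular part of $|\theta|$.
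\end{theoremalph}

\subsection{Sobolev type spaces}
A \emph{constraint} on $\T^n$ is a family of nonzero subspaces $E(\xi)\subset E$, for $\xi\in\R^n\setminus\{0\}$, with the following properties. The subspaces span $E$, one has $E(t\xi)=E(\xi)$ for all real $t\neq0$, and the orthogonal projection $\Pi(\xi)$ onto $E(\xi)$ is smooth in $\xi$. We denote the constraint by $E$, and set $E(0)=\{0\}$ and $\Pi(0)=0$. Its \emph{wave cone} is the closed set $\Lambda_E=\bigcup_\xi E(\xi)$. Define
\[
L^p_E(\T^n)=\{G\in L^p(\T^n,E):\widehat G(\omega)\in E(\omega)\text{ for all }\omega\in\Z^n\}.
\]
The space $C_E(\T^n)$ consists of the continuous fields in $L^1_E(\T^n)$, with the supremum norm.

The Fourier multiplier $\Pi$ defines the \emph{Helmholtz projection} of the constraint. It will always be denoted by $P$, the constraint being clear from the argument. It is the orthogonal projection of $L^2$ onto $L^2_E$, and is a Calder\'on--Zygmund operator \cite{Grafakos}. We also use the standard fact that a smooth symbol of negative order gives the Fourier coefficients of a function in $L^1(\T^n)$.

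Let $\mathcal A(D)$ be a homogeneous operator of positive order, with constant real coefficients, acting on $\C^d$-valued functions. Assume that it is \emph{elliptic}, namely that $\mathcal A(\xi)$ is injective for $\xi\in\R^n\setminus\{0\}$. The \emph{associated constraint} is given by $E(\xi)=\mathcal A(\xi)\C^d$, with $E$ the span of these subspaces. Set
\[
W^{\mathcal A,1}(\T^n)=\{u\in L^1(\T^n,\C^d):\mathcal A(D)u\in L^1\},
\]
and define $C^{\mathcal A}(\T^n)$ likewise. The operator $\mathcal A(D)$ maps the functions with zero mean in these spaces isomorphically onto $L^1_E$ and $C_E$, respectively.

The constants can be disregarded. Indeed, fix a nonzero $v\in E((1,0,\dots,0))$. The fields $g(x_1)v$, with $g$ of zero mean, form a complemented subspace which is isomorphic to its direct sum with $\C$. Hence,
\begin{equation}\label{ident}
W^{\mathcal A,1}(\T^n)\simeq L^1_E(\T^n)\qquad\text{and}\qquad C^{\mathcal A}(\T^n)\simeq C_E(\T^n).
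\end{equation}
For $\mathcal A(D)=\nabla^k$ one recovers $W^{k,1}(\T^n)$ and $C^k(\T^n)$. In this case $E$ is the space of symmetric $k$-tensors over $\C^n$, and $E(\xi)=\C\,\xi^{\otimes k}$.

\section{Isomorphisms between Sobolev type spaces}\label{S:main}

Our results are formulated in terms of two algebraic notions.

\begin{definitionalph}[{\bf Irreducible constraint}]
{\rm A constraint $E$ is \emph{irreducible} if every $D\in\Lin(E,E)$ such that $DE(\xi)\subset E(\xi)$ for all $\xi$ is a multiple of the identity.}
\end{definitionalph}

An irreducible constraint with $\dim E\geq2$ is \emph{canceling} in the sense of \cite{VS}, namely
\begin{equation}\label{cancel}
\bigcap_{\xi\neq0}E(\xi)=\{0\}.
\end{equation}
Otherwise, a map of rank one with range in this intersection would preserve every $E(\xi)$.

\begin{definitionalph}[{\bf Subordinate constraint}]
{\rm Let $E$ and $F$ be constraints on $\T^n$ and $\T^m$. We write $E\preceq F$ if there exists an injective $a\in\Lin(E,F)$ such that, for every $\xi\in\R^n\setminus\{0\}$, one has $aE(\xi)\subset F(\zeta)$ for some $\zeta\in\R^m\setminus\{0\}$.}
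\end{definitionalph}

By compactness and continuity, it suffices to verify this condition for $\xi\in\Xi$.

\begin{theorem}[{\bf Complemented embeddings in the $L^1$ norm}]\label{mainL1}
Let $E$ and $F$ be constraints on $\T^n$ and $\T^m$, with $E$ irreducible. If $L^1_E(\T^n)\cemb L^1_F(\T^m)$, then $E\preceq F$.
\end{theorem}

The counterpart for continuous fields is weaker, but it suffices for isomorphisms.

\begin{theorem}[{\bf Complemented embeddings in the uniform norm}]\label{mainC}
Let $E$ and $F$ be as in Theorem \ref{mainL1}, and assume that $C_E(\T^n)\cemb C_F(\T^m)$.
\\ (i) One has $\dim E\leq\dim F$.
\\ (ii) If $\dim E=\dim F\geq2$ and $F$ is associated with an elliptic operator, then $E\preceq F$.
\end{theorem}

The classification announced in the Introduction is a consequence of these two results.

\begin{theorem}[{\bf Classification of $W^{k,1}$ and $C^k$}]\label{class}
Let $k,l,n,m\in\N$. Let $X$ and $Y$ be either $W^{k,1}(\T^n)$ and $W^{l,1}(\T^m)$, or $C^k(\T^n)$ and $C^l(\T^m)$. The following assertions are equivalent:
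\\ (i) $X\simeq Y$.
\\ (ii) $X\cemb Y$ and $Y\cemb X$.
\\ (iii) Either $(k,n)=(l,m)$, or $n=m=1$.
\\ Moreover, if $W^{k,1}(\T^n)\cemb W^{l,1}(\T^m)$, then
\begin{equation}\label{necess}
n\leq m\qquad\text{and}\qquad\binom{n+k-1}{k}\leq\binom{m+l-1}{l}.
\end{equation}
\end{theorem}

\begin{remark}
{\rm Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. An extension operator shows that $W^{k,1}(\Omega)\cemb W^{k,1}(\T^n)$. The converse relation follows by cutting a function on $\T^n$ with a partition of unity and moving the pieces to disjoint balls in $\Omega$. The same holds for $C^k([0,1]^n)$ and $C^k(\T^n)$. In view of assertion (ii), these spaces also determine $n$ and, if $n\geq2$, the order $k$. We do not claim that the conditions \eqref{necess} are sufficient for a complemented embedding.}
\end{remark}

\begin{example}\label{exsym}
{\rm Let $n\geq2$ and let $\mathcal A(D)$ be the symmetric gradient. Then $E(\xi)=\xi\odot\C^n$. If $\xi$ and $\xi'$ are not parallel, then $E(\xi)\cap E(\xi')=\C\,\xi\odot\xi'$. A map preserving every $E(\xi)$ thus has all the tensors $\xi\odot\xi'$ as eigenvectors. The eigenvalue depends continuously on the pair of unit vectors and takes finitely many values, so it is constant. Hence $E$ is irreducible.

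Since $\dim E(\xi)=n>1$, the constraint $E$ is not subordinate to that of any $\nabla^l$. By Theorem \ref{mainL1}, the space $W^{\mathcal A,1}(\T^n)$ is not isomorphic to a complemented subspace of $W^{l,1}(\T^m)$, whatever $l$ and $m$ are.}
\end{example}

\begin{example}
{\rm Divergence-free fields on $\T^n$, with $n\geq2$, correspond to $E=\C^n$ and $E(\xi)=\xi^\perp$. If $D$ preserves these hyperplanes, then every real $\xi\neq0$ is an eigenvector of the transpose of $D$. Hence $E$ is irreducible. It follows that the space of integrable divergence-free fields determines $n$. For $n\geq3$ it is not isomorphic to a complemented subspace of any $W^{l,1}(\T^m)$.}
\end{example}

\section{$K$-functionals for spaces of constrained fields}\label{S:K}

Throughout this section, $F$ is a constraint on $\T^m$, and $\dist(\cdot,L^1_F)$ is the distance in the $L^1$ norm. Our first result says that the $K$-functionals of the couples $(L^1_F,L^p_F)$ and $(L^1,L^p)$ are equivalent on $L^1_F$. For higher-order divergence-free fields on Euclidean space, this is \cite[Theorem 4.1]{BCS}. The argument given there, after \cite{Bou92}, adapts as follows.

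\begin{theorem}[{\bf $K$-functional under a constraint}]\label{Kthm}
Let $p\in(1,\infty)$ and $A,B>0$. Assume that $G\in L^1_F$ and $G=G'+G''$, with $\|G'\|_1\leq A$ and $\|G''\|_p\leq B$. Then $G=G_1+G_p$, where $G_1\in L^1_F$, $G_p\in L^p_F$, and
\[
\|G_1\|_1\leq cA,\qquad\|G_p\|_p\leq cB.
\]
The constant $c$ depends only on $p$ and on the constraint.
\end{theorem}

\begin{proof}
If $B\leq A$, choose $G_1=G$. Otherwise, set $\lambda=A(B/A)^{p'}>A$. The Calder\'on--Zygmund decomposition at height $\lambda$ gives $G'=H+\sum_iK_i$. Here $|H|\leq c\lambda$ and $\|H\|_1\leq A$, each $K_i$ has zero mean and is supported in a cube $Q_i$, and
\[
\sum_i|Q_i|\leq A/\lambda,\qquad\sum_i\|K_i\|_1\leq2A.
\]
In particular, $\|H\|_p\leq cB$. Set $G_p=P(H+G'')$ and $G_1=G-G_p$. Both fields satisfy the constraint, and $\|G_p\|_p\leq cB$.

Let $O$ be the union of the concentric cubes $2\sqrt m\,Q_i$. Since $G_1=\sum_iK_i+(I-P)(H+G'')$, H\"older's inequality yields
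\[
\int_O|G_1|\,dy\leq2A+c(A/\lambda)^{1/p'}B\leq cA.
\]
Next, $P$ extends continuously from $L^1$ into weak $L^1$. One has $PG=G$, because the Fej\'er means of $G$ belong to $L^2_F$. Thus $G_1=\sum_iPK_i$, with convergence in measure. H\"ormander's condition for the kernel of $P$ gives
\[
\int_{\T^m\setminus O}|G_1|\,dy\leq c\sum_i\|K_i\|_1\leq cA.\qedhere
\]
\end{proof}

\begin{corollary}\label{distcor}
If $g\in L^4(\T^m,F)$, then
\[
\|g-Pg\|_2\leq c\,\dist(g,L^1_F)^{1/3}\,\|g\|_4^{2/3}.
\]
\end{corollary}

\begin{proof}
We may assume that $g\neq0$. Let $G\in L^1_F$ and $A>\|G-g\|_1$. Apply Theorem \ref{Kthm} to $G=(G-g)+g$, with $p=4$. The field $g-G_4=G_1-(G-g)$ has $L^1$ norm at most $cA$ and $L^4$ norm at most $c\|g\|_4$. Since $G_4\in L^2_F$, H\"older's inequality gives
\[
\|g-Pg\|_2\leq\|g-G_4\|_2\leq cA^{1/3}\|g\|_4^{2/3}.
\]
Take the infimum over $G$ and $A$.
\end{proof}

The next lemma shows that multiplications preserve the constraint asymptotically.

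\begin{lemma}\label{comm}
(i) Let $\beta$ be a trigonometric polynomial. Then
\[
P(\beta H)=\beta H+K_\beta H\qquad\text{for }H\in L^1_F,
\]
where $K_\beta$ is a finite sum of operators $H\mapsto e_\omega\,(k_\omega*H)$, with $k_\omega$ integrable and matrix-valued. In particular, $K_\beta$ is compact on $L^1$, and $H\mapsto P(\beta H)$ is bounded on $L^1_F$ and on $C_F$.
\\ (ii) If $H_j\to0$ weakly in $L^1_F$ and $\beta\in L^\infty(\T^m)$, then $\dist(\beta H_j,L^1_F)\to0$.
\end{lemma}

\begin{proof}
For $\beta=e_\omega$, take $\widehat{k_\omega}(\zeta)=\Pi(\zeta+\omega)-\Pi(\zeta)$, which agrees with a symbol of order $-1$ outside a bounded set. This proves (i), and hence (ii) for trigonometric polynomials. A general $\beta$ is the almost everywhere limit of its uniformly bounded Fej\'er means $\beta_i$. The sequence $H_j$ is uniformly integrable by the Dunford--Pettis theorem. Therefore $\sup_j\|(\beta-\beta_i)H_j\|_1\to0$ as $i\to\infty$, and (ii) follows.
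\end{proof}

We can now locate the atoms of a kernel whose action on plane waves nearly satisfies the constraint.

\begin{theorem}[{\bf Atoms lie in the wave cone}]\label{cone}
Let $\kappa$ be an $F$-valued kernel and let $\xi\in\Xi$. Assume that
\begin{equation}\label{conehyp}
\lim_{j\to\infty}\dist\big(\kappa[e_{\omega+j\xi}],L^1_F\big)=0\qquad\text{for every }\omega\in\Z^n.
\end{equation}
Let $Y\subset\T^m$ be a Borel set and let $\sigma:Y\to\T^n$ be a nonsingular Borel map. Then $\kappa_y(\{\sigma(y)\})\in\Lambda_F$ for almost every $y\in Y$.
\end{theorem}

\begin{proof}
Set $\alpha(y)=\kappa_y(\{\sigma(y)\})$. If the conclusion fails, there exist $\alpha_0\in F$, $\delta>0$ and a set $B\subset Y$ of positive measure such that $\dist(\alpha_0,\Lambda_F)\geq2\delta$ and $|\alpha-\alpha_0|\leq\delta$ on $B$. Define
\[
\phi_j=\chi_B\,e_{j\xi}(\sigma),\qquad g_j=\phi_j\alpha.
\]
Plancherel's theorem gives $\|(I-P)(\phi_j\alpha_0)\|_2\geq2\delta|B|^{1/2}$. Consequently,
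\begin{equation}\label{lower}
\|g_j-Pg_j\|_2\geq\delta|B|^{1/2}\qquad\text{for every }j.
\end{equation}
Since $\sigma$ is nonsingular, the Riemann--Lebesgue lemma shows that $g_j\to0$ weakly in $L^1$.

The fields $H_j^\omega=\kappa[e_{\omega+j\xi}]$ are dominated by a fixed integrable function. After passing to a subsequence in $j$, we may assume that $H^\omega_j\to H^\omega$ weakly in $L^1$ for every $\omega$. By \eqref{conehyp}, each sequence $H_j^\omega-H^\omega$ differs from a weakly null sequence in $L^1_F$ by a sequence tending to $0$ in norm. Set
\[
g_j^M=\chi_B\Av e_{-\omega}(\sigma)H_j^\omega,
\]
and let $g^M$ be the weak limit of $g_j^M$ as $j\to\infty$. Lemma \ref{comm} (ii) implies that $\dist(g_j^M-g^M,L^1_F)\to0$.

Apply \eqref{W1} with $\mu=e_{j\xi}\kappa_y$, $\rho=|\kappa_y|$ and $x_0=\sigma(y)$. By dominated convergence, $\|g_j^M-g_j\|_1\leq\varepsilon_M$, where $\varepsilon_M$ is independent of $j$ and tends to $0$ as $M\to\infty$. Hence $\|g^M\|_1\leq\varepsilon_M$, and
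\[
\limsup_{j\to\infty}\dist(g_j,L^1_F)\leq2\varepsilon_M\qquad\text{for every }M.
\]
Thus $\dist(g_j,L^1_F)\to0$. The fields $g_j$ are uniformly bounded, so Corollary \ref{distcor} contradicts \eqref{lower}.
\end{proof}

\section{An asymptotic representation formula}\label{S:repr}

An operator defined on $L^1_E$ need not extend to $L^1(\T^n,E)$, and so Theorem \ref{kalton} does not apply to it. The following substitute is the central step in the proof of Theorem \ref{mainL1}.

\begin{theorem}[{\bf Representation on plane waves}]\label{repr}
Let $E$ be a constraint on $\T^n$, and let $T:L^1_E(\T^n)\to L^1(\T^m,F)$ be bounded. There exist kernels $\kappa^\xi$, for $\xi\in\Xi$, with values in $\Lin(E(\xi),F)$, and a Borel map $a_T:\T^n\times\T^m\to\Lin(E,F)$ with the following properties.
\\ (i) One has $\int|\kappa^\xi_y|(A)\,dy\leq c\|T\|\,|A|$ for every Borel set $A$.
\\ (ii) For every $\omega\in\Z^n$ and $v\in E(\xi)$,
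\[
\lim_{|j|\to\infty}\big\|TP(e_{\omega+j\xi}v)-\kappa^\xi[e_{\omega+j\xi}]v\big\|_1=0.
\]
(iii) For almost every $y$, one has $\kappa_y^\xi(\{x\})=a_T(x,y)|_{E(\xi)}$ for all $x\in\T^n$ and all $\xi\in\Xi$.
\end{theorem}

Part (iii) requires a martingale version of Ornstein's non-inequality. The proof below is that of \cite{KK}, reduced to what we need. We call $(f_1,\dots,f_K)$ a \emph{difference sequence} on $\T^K$ if each $f_i$ is a scalar function of $t_1,\dots,t_i$ alone, with zero mean in $t_i$.

\begin{lemma}\label{ornstein}
Let $u_1,\dots,u_r$ and $w_1,\dots,w_r$ be vectors in two normed spaces. Assume that there is a constant $c_0$ such that
\begin{equation}\label{ornhyp}
\int_{\T^K}\Big\|\sum_{i=1}^Kf_iw_{\iota(i)}\Big\|\,dt\leq c_0\int_{\T^K}\Big\|\sum_{i=1}^Kf_iu_{\iota(i)}\Big\|\,dt
\end{equation}
for all $K$, all maps $\iota:\{1,\dots,K\}\to\{1,\dots,r\}$, and all difference sequences of real trigonometric polynomials. If $\sum_su_s=0$, then $\sum_sw_s=0$.
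\end{lemma}

\begin{proof}
By Fej\'er summation, \eqref{ornhyp} holds for all bounded real difference sequences. Let $V$ be the real span of the vectors $z_s=(u_s,w_s)$, and set $\varphi(u,w)=c_0\|u\|-\|w\|$. For $z\in V$, define
\[
\Phi(z)=\inf\int_{\T^K}\varphi\Big(z+\sum_if_iz_{\iota(i)}\Big)\,dt,
\]
where the infimum is over all $K$, all $\iota$, and all bounded real difference sequences. Then $\Phi\leq\varphi$, and $\Phi(0)=0$ by \eqref{ornhyp}. Since $\varphi$ is Lipschitz continuous and positively homogeneous of degree one, $\Phi$ is finite and has the same two properties.

Moreover, $\Phi$ is convex on lines parallel to any $z_s$. To see this, use a first variable to split $z$ into two points of such a line. Then append almost optimal sequences for the two points, in disjoint groups of variables, each multiplied by the characteristic function of the corresponding event.

Let $\Psi$ be any Lipschitz, positively homogeneous function on $V$ which is convex in all these directions, and fix $s$. The function $\tau\mapsto\Psi(z+\tau z_s)-\tau\Psi(z_s)$ is convex and bounded on $[0,\infty)$, and hence non-increasing. Its limit $\Psi'(z)$ as $\tau\to\infty$ satisfies $\Psi'\leq\Psi$ and inherits the three properties of $\Psi$. In addition,
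\[
\Psi'(z+\tau z_s)=\Psi'(z)+\tau\Psi(z_s)\qquad\text{for }\tau\in\R.
\]
An identity of this kind for $\Psi$ in another direction persists for $\Psi'$. Starting from $\Phi$ and performing this operation for $s=1,\dots,r$, we obtain a linear function $L\leq\varphi$ on $V$. If $w=\sum_sw_s$, then $(0,w)\in V$ and
\[
0=L(0,w)+L(0,-w)\leq-2\|w\|.\qedhere
\]
\end{proof}

The lemma will be applied through the following test fields. A \emph{laminate} is a function $f=\sum_{i=1}^Kf_iv_i$ on $\T^K$. Here $(f_i)$ is a difference sequence of trigonometric polynomials, and $v_i\in E(\xi_i)$ for prescribed $\xi_i\in\Xi$. Given $J=(j_1,\dots,j_K)\in\N^K$ and $h\in\T^n$, set
\[
f^{J,h}(x)=f\big(j_1\xi_1\cdot(x+h),\dots,j_K\xi_K\cdot(x+h)\big),
\]
and define $f_i^{J,h}$ in the same way. We write $o(1)$ for a quantity $q(J,h)$ such that
\[
\limsup_{j_1\to\infty}\cdots\limsup_{j_K\to\infty}\ \sup_h|q(J,h)|=0.
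\]
We write $\varepsilon_M$ for a quantity which is independent of $J$ and $h$ and tends to $0$ as $M\to\infty$. Testing on characters shows that
\begin{equation}\label{weyl}
\int_{\T^n}\Psi(j_1\xi_1\cdot x,\dots,j_K\xi_K\cdot x)\,dx=\int_{\T^K}\Psi\,dt+o(1)\qquad\text{for }\Psi\in C(\T^K).
\end{equation}

Let $\eta$ be a trigonometric polynomial on $\T^n$. Then $\eta f^{J,h}$ is a sum of a fixed number of terms $b\,e_{\omega+qj_i\xi_i}v_i$. In each term $|b|$ is fixed, $q$ is a fixed nonzero integer, and $\omega$ depends only on $j_1,\dots,j_{i-1}$. As $j_i\to\infty$, we have $\Pi(\omega+qj_i\xi_i)v_i\to v_i$, and the projection of the term tends weakly to $0$ in $L^1_E$. Therefore,
\begin{equation}\label{almost}
\begin{gathered}
P(\eta f^{J,h})-\eta f^{J,h}\text{ is a sum of a fixed number of characters}\\
\text{with coefficients }o(1),
\end{gathered}
\end{equation}
and
\begin{equation}\label{compact}
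\|\mathcal KP(\eta f^{J,h})\|=o(1)\qquad\text{for every compact operator }\mathcal K\text{ defined on }L^1_E.
\end{equation}

\begin{proof}[Proof of Theorem \ref{repr}]
\emph{Parts (i) and (ii).} Fix $\xi\in\Xi$ and $v\in E(\xi)$. After an automorphism of the torus, we may assume that $\xi=(1,0,\dots,0)$. Write $x=(x_1,x')$. If $\theta(x')$ is a trigonometric polynomial and $g\in L^1(\T)$, then
\[
P\big(g(x_1)\theta(x')v\big)=g(x_1)\theta(x')v+N_\theta g.
\]
For $\theta=e_{\omega'}$, the operator $N_\theta$ is a convolution in $x_1$ followed by multiplication by $\theta$. Its multiplier is $(\Pi(j,\omega')-I)v=O(1/|j|)$, so that its convolution kernel is in $L^2(\T)$. Let $B_N$ denote the Fej\'er operators on $L^1(\T)$. It follows that, for every $\theta$, the operator $N_\theta$ is bounded between the $L^1$ spaces and $\|N_\theta(I-B_N)\|\to0$ as $N\to\infty$.

Thus $U_\theta g=TP(g\theta v)$ defines a bounded operator from $L^1(\T)$ into $L^1(\T^m,F)$. Let $U_\theta^s$ be the operator given by the singular part of its kernel. It depends linearly on $\theta$, by the uniqueness in Theorem \ref{kalton}. The operator $U_\theta B_N$ has finite rank, and hence an absolutely continuous kernel. The kernels of $U_\theta$ and $U_\theta(I-B_N)$ therefore have the same singular part. Theorem \ref{kalton} and its converse give
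\[
\|U^s_\theta\|\leq c\limsup_{N\to\infty}\|U_\theta(I-B_N)\|\leq2c\,\|T\|\,|v|\,\|\theta\|_1.
\]
The space $L^1(\T^n)$ is the projective tensor product of $L^1(\T)$ and $L^1(\T^{n-1})$. Hence the bilinear map $(g,\theta)\mapsto U_\theta^sg$ extends to a bounded operator from $L^1(\T^n)$ into $L^1(\T^m,F)$. Define $\kappa^\xi v$ as its kernel for $v$ in an orthonormal basis of $E(\xi)$, and extend linearly. This yields (i).

The difference in (ii) is a Fourier coefficient, of order tending to infinity, of the absolutely continuous part of the kernel of $U_{e_{\omega'}}$. So (ii) follows from the Riemann--Lebesgue lemma and dominated convergence.

\smallskip
\emph{Part (iii).} Let $f$ be a laminate. Applying (ii) term by term, we obtain
\begin{equation}\label{onlam}
\Big\|TP(\eta f^{J,h})-\sum_i\kappa^{\xi_i}[\eta f_i^{J,h}]v_i\Big\|_1=o(1)
\end{equation}
for every trigonometric polynomial $\eta$. Let $\sigma:\T^m\to\T^n$ be a Borel map, and set $\alpha_i(y)=\kappa_y^{\xi_i}(\{\sigma(y)\})v_i$. Use \eqref{onlam} with $\eta=e_\omega$. Then use \eqref{W1} with $x_0=\sigma(y)$ and with $\rho$ a fixed multiple of $\sum_i|\kappa_y^{\xi_i}|$. This gives
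\begin{equation}\label{isolate}
\Big\|\Av e_{-\omega}(\sigma)\,TP(e_\omega f^{J,h})-\sum_if_i^{J,h}(\sigma)\,\alpha_i\Big\|_1\leq\varepsilon_M+o(1).
\end{equation}
By \eqref{weyl} and \eqref{almost}, the first term inside the norm has norm at most $\|T\|\,\|f\|_1+o(1)$.

Now integrate with respect to $h$. Since $f_i^{J,h}(\sigma(y))=f_i^{J,0}(\sigma(y)+h)$, the map $\sigma$ disappears from the argument of $f_i$. Using \eqref{weyl} again and letting $M\to\infty$, we obtain
\[
\int_{\T^K}\Big\|\sum_if_i(t)\alpha_i\Big\|_1\,dt\leq\|T\|\int_{\T^K}\Big|\sum_if_i(t)v_i\Big|\,dt.
\]
Apply Lemma \ref{ornstein}, with $L^1(\T^m,F)$ as the second space. It shows that every relation $\sum_sv_s=0$, with $v_s\in E(\xi_s)$, implies
\[
\sum_s\kappa_y^{\xi_s}(\{\sigma(y)\})v_s=0\qquad\text{for almost every }y.
\]
All such relations are linear combinations of countably many of them. Also, countably many maps $\sigma$ exhaust the atoms of all the kernels $\kappa^\xi$. Hence, for $y$ outside a Borel null set and for every $x$, the maps $\kappa_y^\xi(\{x\})$ are restrictions of a single linear map $a_T(x,y)$. This map is defined on $\sum_{\xi\in\Xi}E(\xi)=E$. It is Borel in $(x,y)$, as one sees from a basis of $E$ contained in $\bigcup_{\xi\in\Xi}E(\xi)$. On the exceptional set we put $a_T=0$.
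\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{mainL1}]
Let $S:L^1_E(\T^n)\to L^1_F(\T^m)$ and $R:L^1_F(\T^m)\to L^1_E(\T^n)$ be bounded, with $RS=I$. Let $\kappa^\xi$ and $a=a_S$ be given by Theorem \ref{repr}. Denote by $|a|$ the operator norm, and define
\[
\nu(A)=\int_{\T^m}\sum_{x:\,(x,y)\in A}|a(x,y)|\,dy
\]
for Borel sets $A\subset\T^n\times\T^m$. This measure is finite, since finitely many of the spaces $E(\xi)$ span $E$. For every laminate $f\neq0$, define $\nu$-almost everywhere
\[
\theta_f(x,y)=\frac{\|a(x,y)f\|_{L^1(\T^K)}}{|a(x,y)|\,\|f\|_{L^1(\T^K)}}\in[0,1].
\]

\emph{Step 1: a scalar attached to each operator.} Given a bounded operator $T$ on $L^1_E(\T^n)$, set $D(T)=\int a_T(x,x)\,dx$. Let $\xi\in\Xi$ and $v\in E(\xi)$. Apply \eqref{isolate} with $\sigma$ the identity, $K=1$, $f(t)=e^{it}v$ and $h=0$. Multiplying by $e_{-j\xi}$ and integrating yields
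\begin{equation}\label{diag}
\Big|\Av\int e_{-\omega-j\xi}\,TP(e_{\omega+j\xi}v)\,dx-D(T)v\Big|\leq\varepsilon_M+o(1).
\end{equation}
Thus $D(T)$ is linear in $T$, and $D(I)=I$. The integral in \eqref{diag} is bounded in $j$ and belongs to $E(\omega+j\xi)$, and $\Pi(\omega+j\xi)\to\Pi(\xi)$. Hence $D(T)v\in E(\xi)$. By continuity, $D(T)$ preserves $E(\xi)$ for all real $\xi$. Since $E$ is irreducible, $D(T)$ is a multiple of the identity.

Given trigonometric polynomials $\eta$ on $\T^n$ and $\beta$ on $\T^m$, define
\[
T_{\eta,\beta}G=RP\big(\beta\,SP(\eta G)\big).
\]
This operator is bounded on $L^1_E$ by Lemma \ref{comm}. Write $D(T_{\eta,\beta})=\pi(\eta,\beta)I$. Then $\pi$ is bilinear and $\pi(1,1)=1$.

\smallskip
\emph{Step 2: an estimate for $\pi$.} We claim that
\begin{equation}\label{trace}
|\pi(\eta,\beta)|\leq\|R\|\int|\eta(x)\beta(y)|\,\theta_f(x,y)\,d\nu
\end{equation}
for every laminate $f\neq0$. Set $T=T_{\eta,\beta}$. By Fubini's theorem, Theorem \ref{repr} (iii) and \eqref{isolate},
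\begin{align}\label{t1}
|\pi(\eta,\beta)|\,\|f^{J,0}\|_1&\leq\iint|a_T(x,x)f^{J,h}(x)|\,dx\,dh\\
&\leq\int\Av\|TP(e_\omega f^{J,h})\|_1\,dh+\varepsilon_M+o(1).\nonumber
\end{align}
Owing to \eqref{almost}, the field $P(\eta P(e_\omega f^{J,h}))$ may be replaced with $P(\eta e_\omega f^{J,h})$, up to an error $o(1)$. Next use Lemma \ref{comm} (i), then \eqref{compact} with $\mathcal K=K_\beta S$, and finally \eqref{onlam} for $S$. This gives
\begin{align}\label{t2}
\|TP(e_\omega f^{J,h})\|_1&\leq\|R\|\,\|\beta\,SP(\eta e_\omega f^{J,h})\|_1+o(1)\\
&\leq\|R\|\int|\beta(y)|\,\Big|\int e_\omega\,d\mu_y^{J,h}\Big|\,dy+o(1),\nonumber
\end{align}
where $\mu_y^{J,h}=\eta\sum_if_i^{J,h}\kappa_y^{\xi_i}v_i$. These measures are dominated by a fixed multiple of $\sum_i|\kappa_y^{\xi_i}|$, and
\[
\mu_y^{J,h}(\{x\})=\eta(x)\,a(x,y)f^{J,0}(x+h).
\]
Insert \eqref{t2} into \eqref{t1} and apply \eqref{W2}. We find that
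\[
|\pi(\eta,\beta)|\,\|f^{J,0}\|_1\leq\|R\|\iint|\beta(y)|\sum_x|\eta(x)|\,|a(x,y)f^{J,0}(h)|\,dy\,dh+\varepsilon_M+o(1).
\]
The claim follows from \eqref{weyl} on letting $M\to\infty$.

\smallskip
\emph{Step 3: an injective atom.} By \eqref{trace}, the form $\pi$ is continuous for the $L^2$ norms of the two marginals of $\nu$. It thus extends to bounded Borel functions, and \eqref{trace} remains valid for them.

Let $\mathcal F$ be a finite set of nonzero laminates. Partition $\T^n\times\T^m$ into products $A=A_1\times A_2$ of dyadic cubes of one generation. Then
\[
1=\pi(1,1)\leq\sum_A|\pi(\chi_{A_1},\chi_{A_2})|\leq\|R\|\sum_A\min_{f\in\mathcal F}\int_A\theta_f\,d\nu.
\]
As the partition is refined, the last sum tends to $\int\min_{f\in\mathcal F}\theta_f\,d\nu$, by the martingale convergence theorem. Let $\mathcal F$ increase to the set of nonzero laminates whose polynomials have rational coefficients and whose amplitudes belong to fixed countable dense subsets of the spaces $E(\xi)$. We conclude that $\inf_f\theta_f>0$ on a set $\Sigma$ with $\nu(\Sigma)>0$.

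If $(x,y)\in\Sigma$, then $\|f\|_1\leq c_0\|a(x,y)f\|_1$ for some $c_0=c_0(x,y)$ and, by density, for all laminates $f$. Suppose that $a(x,y)v=0$, and write $v=\sum_sv_s$ with $v_s\in E(\xi_s)$ and $\xi_s\in\Xi$. Lemma \ref{ornstein}, with $u_s=a(x,y)v_s$ and $w_s=v_s$, shows that $v=0$. Hence $a(x,y)$ is injective on $\Sigma$.

\smallskip
\emph{Step 4: the wave cone.} The set $\Sigma$ contains a Borel graph $\{(\sigma(y),y):y\in Y\}$ with $|Y|>0$. We may assume that Theorem \ref{repr} (iii) holds for every $y\in Y$. Then $\kappa_y^\xi(\{\sigma(y)\})\neq0$ on $Y$, so that $\sigma$ is nonsingular by Theorem \ref{repr} (i).

Fix $\xi\in\Xi$, and consider the constraint $\zeta\mapsto\Lin(E(\xi),F(\zeta))$ in the space $\Lin(E(\xi),F)$. Since $S$ takes values in $L^1_F$, Theorem \ref{repr} (ii) shows that $\kappa^\xi$ satisfies \eqref{conehyp} for this constraint. By Theorem \ref{cone}, for almost every $y\in Y$ there exists $\zeta\neq0$ such that $a(\sigma(y),y)E(\xi)\subset F(\zeta)$. As $\Xi$ is countable, one value of $y$ works for all $\xi\in\Xi$. Therefore $E\preceq F$.
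\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
Let $S:C_E(\T^n)\to C_F(\T^m)$ and $R:C_F(\T^m)\to C_E(\T^n)$ be bounded, with $RS=I$. By the Hahn--Banach theorem, there exist uniformly bounded measures $s_y$ on $\T^n$ and $r_x$ on $\T^m$, with values in $\Lin(E,F)$ and $\Lin(F,E)$, such that
\[
SG(y)=\int s_y(dx)\,G(x),\qquad RH(x)=\int r_x(dy)\,H(y).
\]
They can be chosen to form kernels, because a continuous surjection between compact metrizable spaces has a Borel right inverse. Set $a(x,y)=s_y(\{x\})$. Write the measure $r_x(dy)\,dx$ on $\T^n\times\T^m$ in polar form as $b(x,y)\rho$, with $\rho\geq0$. The marginal of $\rho$ on $\T^n$ is absolutely continuous.

\smallskip
\emph{Part (i).} Let $\beta$ be a character of $\T^m$, and define $TG=RP(\beta SG)$. By Lemma \ref{comm} (i), the operator $T$ is represented by the kernel
\[
t_x=\int\beta(y)\,r_x(dy)\,s_y+\int q_x(y)\,s_y\,dy,
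\]
where the matrix-valued functions $q_x$ are bounded in $L^1(\T^m)$. The finite measure $\int|s_y|\,dy$ has only countably many atoms. For every other $x$, one has $a(x,y)=0$ for almost every $y$, and so the second term does not contribute to $t_x(\{x\})$. Hence, for every character $\eta$ of $\T^n$,
\[
D_{\eta,\beta}:=\int\eta(x)\beta(y)\,b\,a\,d\rho=\int\eta(x)\,t_x(\{x\})\,dx.
\]
Let $\xi\in\Xi$ and $v\in E(\xi)$. Since $\Pi(\omega+j\xi)v\to v$, the inequality \eqref{W1} gives
\[
\Big|\Av\int\eta\,e_{-\omega-j\xi}\,TP(e_{\omega+j\xi}v)\,dx-D_{\eta,\beta}v\Big|\leq\varepsilon_M+o(1).
\]
As in Step 1 above, it follows that $D_{\eta,\beta}$ is a multiple of the identity, and that $D_{1,1}=I$. A measure is determined by its Fourier coefficients. Therefore $ba=\lambda I$ holds $\rho$-almost everywhere, for a scalar function $\lambda$ with $\int\lambda\,d\rho=1$.

The set $\Sigma$ on which $ba$ is a nonzero multiple of the identity thus has positive $\rho$-measure. On this set $a$ is injective, which proves (i).

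\smallskip
\emph{Part (ii).} Now $a$ and $b$ are invertible on $\Sigma$. Disintegrate $\rho=\int\rho_y(dx)\,\mu(dy)$, where the $\rho_y$ are probability measures on $\T^n$. The set $\Sigma$ has countable sections over $y$. Hence it contains a Borel graph $\{(\sigma(y),y):y\in Y\}$ such that $\mu(Y)>0$ and $\rho_y(\{\sigma(y)\})>0$ on $Y$.

We claim that the singular part $\mu^s$ of $\mu$ vanishes on $Y$. List as $\gamma_1,\gamma_2,\dots$ the functions $e_{-\omega}\ell$, where $\omega\in\Z^n$ and $\ell$ runs through a basis of the annihilator of $E(\omega)$ in $E^*$. Define the $F^*$-valued measures
\[
\theta_i=\Big(\int\gamma_i(x)\,b(x,y)\,\rho_y(dx)\Big)\,\mu(dy).
\]
If $H\in C_F$, then $\int H\,d\theta_i=\int\gamma_i\,RH\,dx=0$. Thus $\theta_i$ is annihilated by the transpose of the elliptic operator that defines $F$. The kernel of the symbol of this transpose at $\zeta$ is the annihilator of $F(\zeta)$.

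Apply Theorem \ref{DRthm} to $(\theta_1,\dots,\theta_N)$. For $\mu^s$-almost every $y$, there is a unit vector $\zeta$ such that the $\mu$-densities of $\theta_1,\dots,\theta_N$ at $y$ all vanish on $F(\zeta)$. By compactness, $\zeta$ can be taken independent of $N$. Fix such $y$ and $\zeta$, and a nonzero $w\in F(\zeta)$. Then the $E$-valued measure $\tau=b(\cdot,y)w\,\rho_y$ satisfies $\widehat\tau(\omega)\in E(\omega)$ for all $\omega\in\Z^n$.

Apply \eqref{W1} to $e_{j\xi}\tau$, and let first $j$ and then $M$ tend to infinity. This shows that every atom of $\tau$ belongs to $E(\xi)$ for all $\xi\in\Xi$. By continuity and \eqref{cancel}, the measure $\tau$ has no atoms. If $y\in Y$, however, then
\[
\tau(\{\sigma(y)\})=\rho_y(\{\sigma(y)\})\,b(\sigma(y),y)w\neq0.
\]
Hence $\mu^s(Y)=0$, as claimed.

After shrinking $Y$, we may assume that $\mu$ is equivalent to the Lebesgue measure on $Y$ and that $|Y|>0$. The map $\sigma$ is then nonsingular, because $\rho_y(\{\sigma(y)\})>0$ on $Y$ and the marginal of $\rho$ on $\T^n$ is absolutely continuous. For $\xi\in\Xi$ and $v\in E(\xi)$, one has
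\[
\big\|s[e_{\omega+j\xi}]v-SP(e_{\omega+j\xi}v)\big\|_\infty\to0\qquad\text{as }j\to\infty.
\]
So the kernel $s_y|_{E(\xi)}$ satisfies \eqref{conehyp} for the constraint $\zeta\mapsto\Lin(E(\xi),F(\zeta))$. As in Step 4 above, Theorem \ref{cone} provides a point $y\in Y$ at which the injective map $a(\sigma(y),y)$ sends each $E(\xi)$, $\xi\in\Xi$, into some $F(\zeta)$. Therefore $E\preceq F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $E$ and $F$ be the constraints associated with $\nabla^k$ on $\T^n$ and with $\nabla^l$ on $\T^m$. A map preserving every $E(\xi)$ has all the tensors $\xi^{\otimes k}$, $\xi\neq0$, as eigenvectors. The eigenvalue is a continuous function with finitely many values on real projective space, and hence is constant. These tensors span $E$, so $E$ is irreducible. The same applies to $F$.

The cone $\Lambda_E$ has Hausdorff dimension $n+1$, and $\dim E=\binom{n+k-1}{k}$. An injective linear map preserves Hausdorff dimension. Therefore $E\preceq F$ implies \eqref{necess}. The last assertion of the theorem now follows from \eqref{ident} and Theorem \ref{mainL1}.

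Assume (ii). For the Sobolev spaces, Theorem \ref{mainL1} gives $E\preceq F$ and $F\preceq E$. For the spaces $C^k$, Theorem \ref{mainC} (i) gives $\dim E=\dim F$. If this dimension equals $1$, then $n=m=1$. Otherwise, Theorem \ref{mainC} (ii) again gives $E\preceq F$ and $F\preceq E$.

These two relations force equality in both inequalities of \eqref{necess}. Thus $n=m$. If $n\geq2$, then $\binom{n+k-1}{k}$ is strictly increasing in $k$, whence $k=l$. This proves (iii).

If $n=m=1$, the constraints $E$ and $F$ coincide, so (iii) implies (i) by \eqref{ident}. That (i) implies (ii) is obvious.
\end{proof}

\end{document}
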